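\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\OO}{\mathcal O}
\newcommand{\VV}{\mathcal V}
\newcommand{\WW}{\mathcal W}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\nn}{\mathbf n}
\newcommand{\ii}{\mathbf i}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ddb}{i\partial\bar\partial}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
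\DeclareMathOperator{\im}{Im}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\begin{document}

\title[Almost quarter-pinched K\"ahler--Einstein manifolds]{Almost quarter-pinched K\"ahler--Einstein manifolds that are not ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge2$ and $\varepsilon>0$ we construct a compact K\"ahler--Einstein manifold of complex dimension $n$, with sectional curvature in $[-1-\varepsilon,-1/4]$, that is not homotopy equivalent to a ball quotient. This is the K\"ahler analogue of the pinching theorem of Gromov and Thurston, and it answers a question of Deraux and Seshadri. The main step is the construction of compact complex hyperbolic cone manifolds with cone angle close to $2\pi$.
\end{abstract}

\maketitle

\section{Introduction}

Gromov and Thurston \cite{GT} constructed closed manifolds with curvature arbitrarily close to $-1$ that carry no hyperbolic metric. In complex dimension $n\ge 2$, a negatively curved K\"ahler metric is at best $\frac14$-pinched, with equality only for quotients of the ball $\B=\B^n$. Deraux and Seshadri \cite{DS} proved that an almost $\frac14$-pinched compact K\"ahler manifold has almost the Chern ratios of a ball quotient. They left open whether such manifolds exist, other than ball quotients.

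The best previous results are as follows. Negatively curved compact K\"ahler manifolds not covered by the ball were found by Mostow and Siu \cite{MS} for $n=2$, by Deraux \cite{De} for $n=3$, and by Stover and Toledo \cite{ST}, using Zheng's metrics \cite{Z}, for all $n$. Guenancia and Hamenst\"adt \cite{GH} obtained negatively curved K\"ahler--Einstein examples; see also \cite{LM}. None of these constructions gives pinching close to $\frac14$. Minemyer \cite{M1,M2} put almost $\frac14$-pinched \emph{Riemannian} metrics on Stover--Toledo manifolds. These metrics are not K\"ahler, and \cite{M1} records the K\"ahler question as open. We answer it.

\begin{main}\label{A}
For every $n\ge2$ and $\varepsilon>0$ there is a compact K\"ahler--Einstein manifold of complex dimension $n$ whose sectional curvatures lie in $[-1-\varepsilon,-\frac14]$ and which is not homotopy equivalent to a compact ball quotient.
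\end{main}

So there is no gap theorem for negatively curved K\"ahler metrics, even among Einstein metrics.

The idea is to divide $\B$ by a lattice containing complex reflections of large order $m$, and then take a cover branched to order $m+1$. The cone angle is $2\pi(m+1)/m$, and smoothing it changes the curvature by $O(1/m)$. Gromov and Thurston used rotational symmetry in a similar way in the real case. The difficulty here is the existence of the cover: the branch divisor has negative normal bundle and so is never null-homologous.

Stover and Toledo, with an argument they attribute to Bergeron, show that the class of a totally geodesic divisor becomes a sum of products of $1$-forms on a torsion-free congruence cover. This yields cone angles that are multiples of $2\pi$. We need $1$-forms that are invariant under all the reflections.

\begin{main}\label{B}
Let $n\ge2$, let $m\ge7$ be prime, and let $R>0$. There is a cocompact lattice $\Gamma<\mathrm{PU}(n,1)$ with torsion such that:
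\begin{enumerate}
\item[(a)] Every nontrivial finite subgroup is generated by a complex reflection of order $m$, and distinct mirrors are at distance greater than $R$. Thus $Y=\Gamma\backslash\B$ is a smooth projective variety, and the mirrors project to a smooth divisor $D$.
\item[(b)] The class $[D]\in H^2(Y;\Q)$ is a sum of cup products of classes in $H^1(Y;\Q)$.
\end{enumerate}
\end{main}

Section \ref{s:geo} deduces Theorem \ref{A} from Theorem \ref{B}. Sections \ref{s:rot} and \ref{s:theta} use theta series to reduce Theorem \ref{B} to a vanishing theorem for Hilbert modular forms, Theorem \ref{C}. Sections \ref{s:alg}--\ref{s:inf} prove that theorem.

\section{Theorem \ref{B} implies Theorem \ref{A}}\label{s:geo}

\subsection{The branched cover}
This step follows \cite{ST}. Let $\nu\ge1$. By (b), $a[D]=\sum\alpha_i\cup\alpha_i'$ in $H^2(Y;\Z)$ for some integer $a>0$ and integral classes $\alpha_i,\alpha'_i$. On the cover with group $H_1(Y;\Z/a\nu)$ the $\alpha_i$ are divisible by $a\nu$. There $[D]$ is divisible by $\nu$ up to a torsion class, and this class dies in a further finite cover $Y'$.

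Hence there is a cyclic cover $M\to Y'$ of degree $\nu$, totally ramified along the preimage of $D$, with $M$ smooth and projective \cite[\S2]{ST}. It is a complex hyperbolic cone manifold of angle $2\pi\nu/m$. We take $\nu=m+1$ and put $\beta=(m+1)/m$.

\subsection{The metric}
We use Calabi's ansatz; the Einstein model is the one studied in \cite{GH,LM}. Take coordinates $(\xi,w)\in\C^{n-1}\times\C$ on $\B$ in which a given mirror is $\{w=0\}$. Local coordinates on $M$ are $(\xi,w')$ with $w'^{\,m+1}=w^m$. The function $t=\log\bigl(|w|^2/(1-|\xi|^2)\bigr)$ depends only on the distance to the mirror. Choose $R$ so large that the tubes $\{e^t\le\frac23\}$ about distinct mirrors are disjoint.

Put $\omega_0=-\ddb\log(1-|\xi|^2)$ and consider
\[
\omega=\omega_0+\ddb\Psi(t)=\tau\,\omega_0+\tau'\,i\partial t\wedge\bar\partial t,\qquad \tau=1+\Psi'(t).
\]
This form is invariant under the stabilizer of the mirror. The ball metric corresponds to $\Psi=-\log(1-e^t)$, for which $\tau'=\tau^2-\tau$.

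Fix a smooth function $\chi$ equal to $1$ on $(0,\frac32]$ and to $0$ on $[2,\infty)$. Set
\[
\tau_0=1+\frac{\beta^{-1}-1}{n+1},\qquad c=\tau_0^n(1-\tau_0),\qquad
\phi(\tau)=\tau^2-\tau+c\,\chi(\tau)\tau^{1-n}.
\]
Then $\phi(\tau_0)=0$ and $\phi'(\tau_0)=1/\beta$, and $\phi>0$ on $(\tau_0,\infty)$ when $m$ is large. Define $\Psi$ by requiring that $\tau'=\phi(\tau)$ and that $\Psi=-\log(1-e^t)$ for $e^t\ge\frac12$.

The function $1/(\beta\phi)-1/(\tau-\tau_0)$ is smooth in $(\tau,\beta)$. Therefore
\[
s=e^{t/\beta}=|w'|^2(1-|\xi|^2)^{-1/\beta}
\]
equals $\tau-\tau_0$ times a positive smooth function of $(\tau,\beta)$. It follows that $\Psi=(\tau_0-1)t+\Psi_1(s)$, where $\Psi_1'(s)=\beta(\tau-\tau_0)/s$ is smooth in $(s,\beta)$ up to $s=0$. So $\omega=\tau_0\omega_0+\ddb\Psi_1(s)$ is smooth in $(\xi,w',\beta)$, and it is the ball metric when $\beta=1$.

By invariance it suffices to estimate $\omega$ along $\xi=0$, $e^t\le\frac12$, which is a compact set. Thus for large $m$ we obtain a K\"ahler metric $\omega$ on $M$ whose curvature tensor differs from that of the ball by $O(1/m)$ in every $C^j$ norm. The constants depend only on $n$ and $j$.

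The volume form is proportional to $\tau^{n-1}\phi\,|w|^{-2}(1-|\xi|^2)^{-n}$ in the coordinates $(\xi,w)$. Hence $\mathrm{Ric}\,\omega+(n+1)\omega=-\ddb h$, where
\[
h=\log(\tau^{n-1}\phi)-t-(n+1)\Psi,\qquad dh/dt=c\,\chi'(\tau)\tau^{1-n}.
\]
The function $h$ vanishes outside the tubes, is constant near their cores, and is $O(1/m)$ in every $C^j$ norm. The form $\omega+\ddb v$ is K\"ahler--Einstein if
\[
\log\frac{(\omega+\ddb v)^n}{\omega^n}-(n+1)v=-h .
\]
The universal covers of the manifolds $(M,\omega)$ have uniformly bounded geometry. By the maximum principle and the Schauder estimates, the linearization $\Delta_\omega-(n+1)\colon C^{4,1/2}\to C^{2,1/2}$ has a uniformly bounded inverse. The inverse function theorem gives a solution with $\|v\|_{C^{4,1/2}}=O(1/m)$. For large $m$, a multiple of this K\"ahler--Einstein metric has curvature in $[-1-\varepsilon,-\frac14]$.

\subsection{The homotopy type}
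A totally geodesic divisor $D_0$ in a ball quotient has normal bundle with real Chern class $-\frac1nc_1(K_{D_0})\ne0$. A component $D_0$ of the ramification divisor in $M$ therefore has normal bundle with class $-\frac m{m+1}\cdot\frac1nc_1(K_{D_0})$. If $M$ were a ball quotient, then $D_0$ would be totally geodesic in it, being a component of the fixed set of an automorphism. This is a contradiction.

By Siu's theorem \cite{Si}, a compact K\"ahler manifold homotopy equivalent to a compact ball quotient of dimension at least $2$ is itself a ball quotient. Theorem \ref{A} follows.

\section{Rotations and Hilbert modular forms}\label{s:rot}

Fix a prime $m\ge7$, a primitive $m$th root of unity $\zeta$, and a prime $\ell>4m^2+1$. Let $E$ be the $m\ell$th cyclotomic field and $F$ its maximal real subfield, of degree $d$ and different $\fd$. Then $E=F(\zeta)$, and $E/F$ is unramified at all finite places. The norm of a prime $\fp$ of $F$ is a power of $\ell$ or is $\equiv\pm1\pmod\ell$. So every residue field $\F_\fp$ has more than $4m^2$ elements.

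Write $\A$ and $\A_f$ for the ad\`eles and finite ad\`eles of $F$. The group $\Lambda=\SL_2(F)$ acts on the product $\HH$ of $d$ upper half planes, indexed by the real places $w$. Put $J(\gamma,z)=\prod_w(c_wz_w+d_w)$, where $(c,d)$ is the bottom row of $\gamma$, and put $\nn(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$.

Let $K<\SL_2(\A_f)$ be the maximal compact subgroup of matrices with integral diagonal entries, upper right entry in $\hat\fd^{-1}$ and lower left entry in $\hat\fd$. It fixes a vertex $y_\fp$ in the Bruhat--Tits tree at each prime $\fp$. By a \emph{vertex} we mean a family $o=(o_\fp)$ of vertices of these trees with $o_\fp=y_\fp$ for almost all $\fp$. The stabilizer of $o$ in $\SL_2(\A_f)$ acts on the neighbours of $o_\fp$ as $\mathrm{PSL}_2(\F_\fp)$ acts on $\mathbb P^1(\F_\fp)$.

Let $X=\SL_2(\A_f)/K$ be the orbit of $y$, and let $\Lambda_y=\Lambda\cap K$. For an ideal $\fa\subset\OO_F$, let $S_\fa$ be the finite set of vertices at distance $2v_\fp(\fa)$ from $y$ at every $\fp$. These sets partition $X$. By strong approximation, $\Lambda_y$ is transitive on each of them. Put $X_N=\bigcup_{\fa\mid N}S_\fa$.

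An element $\rho\in\Lambda$ of order $m$ has a unique fixed point $z_\rho\in\HH$. We call $\rho$ a \emph{rotation} if $J(\rho,z_\rho)=1$. This condition is invariant under conjugation in $\Lambda$.

\begin{lem}\label{l:rot}
Every vertex $o$ is fixed by a rotation that acts nontrivially on the neighbours of $o_\fp$ for every $\fp$.
\end{lem}

\begin{proof}
Identify $F^2$ with $E$ and let $\rho_0$ be multiplication by $\zeta$. The factors of $J(\rho_0,z_{\rho_0})$ are the images of $\zeta$ under the embeddings in a CM type $\Phi$ of $E$. Conjugation by $g\in\mathrm{GL}_2(F)$ changes $\Phi$ exactly at the places where $\det g<0$.

Label the embeddings of $E$ by $(a,b)\in(\Z/m)^\times\times(\Z/\ell)^\times$. Changing the identification, we may assume that $\Phi=\{(a,b):0<b<\ell/2\}$. Then $\rho_0$ is a rotation. Let $T$ consist of the three places given by $(1,1)$, $(2,1)$, $(-3,1)$. Since $1+2-3=0$, the conjugate $g\rho_0g^{-1}$ is a rotation whenever $\det g$ is totally positive or is negative exactly on $T$.

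The lattice $\OO_F[\zeta]$ defines a vertex $o^*$ fixed by $\rho_0$, and $\rho_0$ is nonscalar on this lattice modulo every prime. The same holds for $eo^*$ with $e\in\A_{E,f}^\times$. Write $o=ho^*$ with $h\in\mathrm{GL}_2(\A_f)$. As $|T|$ is odd, class field theory gives $\det h=\lambda\,\mathrm N_{E/F}(e)$, where $\lambda\in F^\times$ has one of the two sign patterns above. By strong approximation, $o=geo^*$ for some $g\in\mathrm{GL}_2(F)$ of determinant $\lambda$. Take $g\rho_0g^{-1}$.
\end{proof}

A \emph{solution} on a subset $X'\subset X$ is a function $f(x;z)$ on $X'\times\HH$, holomorphic in $z$, such that
\begin{equation}\label{sol}
\sum_{i\in\Z/m}f(\rho^ix;z_\rho)=0
\end{equation}
whenever $\rho$ is a rotation and all $\rho^ix$ lie in $X'$. The action of $\Lambda$ in weight $k$ is
\[
(\gamma f)(x;z)=J(\gamma^{-1},z)^{-k}f(\gamma^{-1}x;\gamma^{-1}z).
\]
It takes solutions to solutions. If $f$ is invariant under a congruence subgroup, each $f(x)=f(x;\cdot)$ is a Hilbert modular form. We write $f(x)=\sum_ta_t(f(x))q^t$, where $q^t=\exp(2\pi i\sum_w t_wz_w)$ and $t\in F$ is totally nonnegative.

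\begin{main}\label{C}
Let $k\ge1$, and let $\Lambda_0<\Lambda_y$ be a congruence subgroup containing $\nn(\fd^{-1})$. Every positive integer has a multiple $N$ with the following property. If $f$ is a $\Lambda_0$-invariant solution of weight $k$ on $X_N$, then $a_t(f(x))=0$ for all $x\in S_N$ and all $t\in\Q\cap[0,1)$.
\end{main}

\section{Theorem \ref{C} implies Theorem \ref{B}}\label{s:theta}

\subsection{The lattice}
Let $V_0$ be a Hermitian space over $E$ of signature $(n-1,1)$ at one place and positive definite at the others. Let $V_1=Ee$ with $\langle e,e\rangle=1$, and put $V=V_0\oplus V_1$. The ball $\B$ is the space of negative lines at the indefinite place. A totally positive vector $v$ defines the hyperplane $\B_v\subset\B$ orthogonal to it.

Hermitian lattices over an unramified or split local extension are diagonalizable, and are classified by their rank and their elementary divisors in the dual lattice \cite{J}. Choose an integral lattice $L_0\subset V_0$ such that $L_0^*/L_0$ is killed by a squarefree ideal. Put $L_1=\OO_Ee$ and $L=L_0\oplus L_1$. Let $\pi$ be the projection onto $V_1$, and let $\sigma=1+(\zeta-1)\pi$.

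Let $N$ be a large integer divisible by $m$ and by the primes at which $L$ is not unimodular. Define
\[
\Gamma=\{\gamma\in\mathrm U(L):\gamma\equiv\sigma^i \bmod (1-\zeta)N\text{ for some }i\},\qquad
\mathbf K=\{\kappa\in\mathrm U(\hat L):\kappa\pi\equiv\pi\kappa\bmod N\}.
\]
Then $\Gamma\subset\mathbf K$. The group $\Gamma$ contains no nontrivial scalars and acts cocompactly on $\B$. Its principal congruence subgroup of level $(1-\zeta)N$ is torsion-free and has index $m$.

So a nontrivial finite subgroup is generated by an element $\sigma'\equiv\sigma$ of order $m$. The spectral projections of $\sigma'$ are integral and congruent to those of $\sigma$ modulo $(1-\zeta)N/m$, so they have the same ranks. Thus
\[
\sigma'=1+(\zeta-1)\pi',
\]
where $\pi'$ is an orthogonal projection of rank one and $\pi'\equiv\pi\bmod N$. Conversely, each such $\pi'$ gives an element of $\Gamma$.

The summand $\pi'L$ is unimodular. This is clear at primes not dividing $N$, and at the others it follows from $\pi'e\equiv e$. We draw two consequences.

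First, the classification of lattices gives $\kappa\in\mathrm U(\hat L)$ with $\kappa\pi\kappa^{-1}=\pi'$. Hence
\begin{equation}\label{conj}
\sigma'\text{ is conjugate to }\sigma\text{ in }\mathbf K.
\end{equation}

Second, the discriminant of the line $\pi'V$ is a local norm at every place except possibly the indefinite one, so it is a global norm. Thus $\pi'V$ contains a vector $v$ of norm $1$, and $\sigma'$ is a reflection with mirror $\B_v$.

Let $\beta_1,\dots,\beta_h$ represent the finite group $E^1\backslash E^1(\A_f)/\hat\OO_E^1$, where the superscript denotes elements of norm one. A vector of norm $1$ in $N\hat L_0\oplus\hat L_1$ defines a projection congruent to $\pi$ modulo $N$. Conversely $\pi'L\subset NL_0\oplus L_1$. It follows that
\begin{equation}\label{mirrors}
\sum_{j=1}^h\ \sum_{\substack{v\in V\cap\beta_j(N\hat L_0\oplus\hat L_1)\\ \langle v,v\rangle=1}}\B_v
\end{equation}
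is the sum of all mirrors of $\Gamma$, each with multiplicity equal to the number of roots of unity in $E$.

If $\sigma'\ne\sigma''$ are two such reflections with mirrors at distance at most $R$, then $\sigma'^{-1}\sigma''\equiv1\bmod N$ moves some point by at most $2R$. Since $\mathrm U(L)$ is discrete and cocompact, this is impossible for large $N$. So (a) holds for $\Gamma$.

Let $\mathcal C\subset H^2(\Gamma\backslash\B;\C)$ be the subspace of classes that become sums of cup products of degree-one classes on some finite index subgroup \emph{containing all reflections of $\Gamma$}. To prove Theorem \ref{B} it suffices to show that the class of \eqref{mirrors} lies in $\mathcal C$ for suitable $N$. We then replace $\Gamma$ by such a subgroup.

\subsection{Theta series}
Let $V_f=V\otimes_F\A_f$. The Schwartz space $\mathcal S(V_f)=\mathcal S(V_{0,f})\otimes\mathcal S(V_{1,f})$ carries the linear action of $\mathrm U(V_f)$. It also carries the commuting Weil representation of $\SL_2(\A_f)$, which is the tensor product of the Weil representations on the two factors. We use two known facts.

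\smallskip\noindent
\textbf{(T1)} (Kudla--Millson \cite{KM}.) For $z\in\HH$ and $\varphi\in\mathcal S(V_f)$ there is a closed $(1,1)$-form $\theta(z,\varphi)$ on $\B$, linear and $\mathrm U(V)$-equivariant in $\varphi$, with
\[
\theta(\gamma z,\gamma\varphi)=J(\gamma,z)^{n+1}\theta(z,\varphi)\qquad(\gamma\in\Lambda).
\]
If $\varphi$ is $\Gamma$-invariant, the class $[\theta(z,\varphi)]\in H^2(\Gamma\backslash\B;\C)$ is holomorphic in $z$. For totally positive $t$, its $t$th Fourier coefficient is a fixed nonzero multiple of the class of $\sum_{\langle v,v\rangle=t}\varphi(v)\B_v$. The restriction of $\theta(z,\varphi_0\otimes\varphi_1)$ to $\B_e$ is the product of the corresponding form for $(V_0,\varphi_0)$ and the weight one theta series of $\varphi_1$. For each $z$, this restriction is nonzero for some $\varphi_0,\varphi_1$.

\smallskip
For the second fact, let $\rho$ be a rotation. Give $W=E\otimes_FF^2$ the skew-Hermitian form extending the determinant, so that $V\otimes_FF^2=V\otimes_EW$. The eigenlines $W_1,W_2$ of $\rho$ are orthogonal, and $W_2\cong-W_1$. Let $(\omega,\Omega)$ be the smooth Weil representation of $\mathrm U(V_f)$ attached to $V\otimes W_1$. The decomposition of $W$ gives a $\mathrm U(V_f)$-equivariant identification $\mathcal S(V_f)=\Omega\otimes\overline\Omega$, compatible with the Heisenberg groups.

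\smallskip\noindent
\textbf{(T2)} (\cite{Ka}, \cite[Part 1]{BMM}.) There are a linear map $\phi\mapsto\alpha_\phi$ from $\Omega$ to closed $1$-forms on $\B$, and a character $\chi$ of $E^1$, such that
\[
\theta(z_\rho,\phi\otimes\overline{\phi'})=\alpha_\phi\wedge\overline{\alpha_{\phi'}},\qquad
\alpha_{\omega(\gamma)\phi}=\chi(\det\gamma)\,\gamma_*\alpha_\phi\quad(\gamma\in\mathrm U(V)),
\]
after rescaling the identification.

\smallskip
Indeed, the theta distribution of $V\otimes W$ is the product of those of $V\otimes W_1$ and $V\otimes W_2$. In the Fock model at $z_\rho$, the Kudla--Millson cocycle is the exterior product of a holomorphic and an antiholomorphic cocycle of degree one. Concretely, its coefficients $(\delta_{ab}-4\pi v_a\bar v_b)e^{-2\pi|v|^2}$ are the Heisenberg matrix coefficients between first excited states.

\begin{lem}\label{l:cup}
Let $\rho$ be a rotation, and let $1\otimes\rho$ denote its action on the factor $\mathcal S(V_{1,f})$ alone. If $\varphi$ is fixed by $\mathbf K$ and by $1\otimes\rho$, then $[\theta(z_\rho,\varphi)]\in\mathcal C$.
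\end{lem}

\begin{proof}
Put $\tilde\sigma=\chi(\zeta)^{-1}\omega(\sigma)$, so that $\tilde\sigma^m=1$ and $\alpha_{\tilde\sigma\phi}=\sigma_*\alpha_\phi$. Let $\zeta^{j}$ and $\zeta^{-j}$ be the eigenvalues of $\rho$ on $W_1$ and $W_2$. The operators $1\otimes\rho$ and $\tilde\sigma^j\otimes\overline{\tilde\sigma}{}^{\,-j}$ implement the same symplectic automorphism of $V\otimes W$, so they are proportional.

Both operators preserve the nonzero linear map $\varphi\mapsto\theta(z_\rho,\varphi)|_{\B_e}$. For the first this follows from (T1) and $J(\rho,z_\rho)=1$. For the second it follows from (T2), since $\sigma$ fixes $\B_e$ pointwise. So the two operators are equal.

Our $\varphi$ is also fixed by $\sigma\in\mathbf K$, which acts as $\tilde\sigma\otimes\overline{\tilde\sigma}$. As $m$ is odd, $\varphi$ is fixed by $\tilde\sigma\otimes1$ and by $1\otimes\overline{\tilde\sigma}$.

Let $A,A'\subset\Omega$ be the smallest subspaces with $\varphi\in A\otimes\overline{A'}$. They are finite dimensional, stable under $\mathbf K$, and fixed pointwise by $\tilde\sigma$. By \eqref{conj}, the forms $\alpha_\phi$ with $\phi\in A+A'$ are invariant under every reflection of $\Gamma$. They are also invariant under a subgroup of finite index. Now apply (T2).
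\end{proof}

\subsection{Conclusion}
The characteristic function $\varphi_1$ of $\hat L_1$ is fixed by $K$, since $E/F$ is unramified. So $\varphi_x=g\varphi_1$ is well defined for $x=gy\in X$. The characteristic function $\varphi_0$ of $\hat L_0$ is fixed by an open subgroup $K_0<K$ whose factor at each prime is $K_\fp$ or its upper triangular Iwahori subgroup. Let $\Lambda_0=\Lambda\cap K_0$. Choose $N$ by Theorem \ref{C} with $k=n+1$, large and divisible as required above.

Each $x\in X_N$ has the form $k_0\diag(a,a^{-1})y$ with $k_0\in K_0$ and $|v_\fp(a)|\le v_\fp(N)$ for all $\fp$. Hence $\varphi_0\otimes\varphi_x$ is a multiple of the $k_0$-translate of the characteristic function of $\hat L_0\oplus a^{-1}\hat L_1$. The off-diagonal blocks of an element of $\mathbf K$ are divisible by $N$, so $\mathbf K$ preserves this lattice. Therefore $\varphi_0\otimes\varphi_x$ is $\mathbf K$-invariant.

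Let $\eta$ be a linear functional on $H^2(\Gamma\backslash\B;\C)$ that vanishes on $\mathcal C$. Regard $\beta_j$ as a central element of $\mathrm U(V_f)$, and set
\[
f(x;z)=\eta\bigl[\theta(z,\beta_j(\varphi_0\otimes\varphi_x))\bigr]\qquad(x\in X_N).
\]
By (T1), $f$ is holomorphic and $\Lambda_0$-invariant of weight $n+1$. Lemma \ref{l:cup}, applied to $\sum_i\beta_j(\varphi_0\otimes\varphi_{\rho^ix})$, shows that $f$ is a solution.

Apply Theorem \ref{C} with $x=\diag(N,N^{-1})y$ and $t=N^{-2}$. Here $\varphi_x$ is a multiple of the characteristic function of $N^{-1}\hat L_1$. So $\eta$ kills the class of the $j$th inner sum in \eqref{mirrors}. As $\eta$ and $j$ are arbitrary, the class of \eqref{mirrors} lies in $\mathcal C$. This proves Theorem \ref{B}.

\section{A lemma on finite groups}\label{s:alg}

Let $G=\mathrm{PSL}_2(\F_\fp)$, a nonabelian simple group, and put $Q=|\F_\fp|>4m^2$. Every projective representation of $G$ lifts to $\SL_2(\F_\fp)$. By the character table, a nontrivial irreducible character of that group has degree at least $(Q-1)/2$, and has absolute value at most $\sqrt Q+1$ off the centre. Since $(Q-1)/2>(m-1)(\sqrt Q+1)$, we obtain:

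\smallskip\noindent
$(*)$ \emph{In an irreducible projective representation of $G$ of dimension greater than one, every element of order $m$ has $m$ distinct eigenvalues.}

\smallskip
A \emph{line sum} in $\C[(\Z/m)^s]$ is the sum of the $m$ points obtained by varying one coordinate and fixing the others.

\begin{lem}\label{l:alg}
Every conjugacy class of elements of order $m$ in $G$ contains a sequence $c_1,\dots,c_s$ with the following property. For each $g\in G$, the space $\C[(\Z/m)^s]$ is spanned by the line sums together with the points $\ii=(i_1,\dots,i_s)$ satisfying $c_1^{i_1}\cdots c_s^{i_s}=g$.
\end{lem}

\begin{proof}
The argument is a variant of Clifford theory. Choose an infinite sequence $c_1,c_2,\dots$ in the class, containing each of its elements infinitely often.

By a \emph{module} we mean a sequence $(U_j)_{j\ge0}$ of finite dimensional vector spaces with maps $A_i\colon U_{j-1}\to U_j$ for $i\in\Z/m$. It is \emph{graded} if $U_j=\bigoplus_{g\in G}U_{j,g}$ and $A_iU_{j-1,g}\subset U_{j,gc_j^i}$.

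Let $W_1$ be spanned by vectors $e_i$, $i\in\Z/m$, subject to $\sum e_i=0$. Let $W_j=W_1^{\otimes j}$ and $A_iw=w\otimes e_i$, so that $\sum_iA_i=0$ on $W$. Let $W_j^g$ be the span of the $e_{i_1}\otimes\dots\otimes e_{i_j}$ with $c_1^{i_1}\cdots c_j^{i_j}=g$. The spaces $U_{j,g}=W_j/W_j^g$ form a graded module $U$ generated by $U_0$. We must show that some $U_j$ is zero.

Suppose not. Since $U$ is finitely generated, Zorn's lemma gives a graded quotient $\Sigma$ with all $\Sigma_j\ne0$, in which every nonzero graded submodule contains $\Sigma_j$ for all large $j$. In particular, no nonzero homogeneous vector of $\Sigma$ is killed by all the $A_i$.

Let $\mathcal D$ be the algebra of families of endomorphisms of the $\Sigma_j$ that are defined for large $j$ and commute with the $A_i$. We identify families that agree for large $j$. This algebra is $G$-graded: degree $h$ means that $\Sigma_{j,g}$ is sent into $\Sigma_{j,hg}$.

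The kernel of a homogeneous element is a graded submodule, so every nonzero homogeneous element is invertible. Subtracting an eigenvalue shows that the elements of degree $1$ are scalars. Thus $\mathcal D$ is a twisted group algebra of a subgroup $G_0<G$. For large $j$,
\begin{equation}\label{free}
\bigoplus_{h\in G_0}\Sigma_{j,hg}=\mathcal D\otimes\Sigma_{j,g}.
\end{equation}
Let $I$ be the two-sided ideal of those $b\in\mathcal D$ with $b\sum_iA_i=0$ for large $j$.

\step{The ideal $I$ has a nonzero element with fewer than $|G|$ homogeneous components.}
Let $S$ be the image of the diagonal map $W\to U\to\Sigma$. The image of $1\in W_0$ is nonzero, since its components generate $\Sigma$. Its component of degree $1$ vanishes, since $U_{0,1}=0$.

Choose a nonzero $v$ in some $S_j$ with as few nonzero components as possible, and let $v_g\ne0$ be one of them. Let $a$ be a linear combination of words in the $A_i$ of a given length, applied from level $j$. If $av_g=0$, then each $G$-homogeneous part of $a$ kills $v_g$, and hence kills $v$ by minimality. So $av_g\mapsto av$ is a well defined nonzero element of $\mathcal D$. It has fewer than $|G|$ components. It lies in $I$ because its image lies in $S$.

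\step{Every nonzero element of $I$ has $|G|$ homogeneous components.}
Take $0\ne v\in\Sigma_{j-1,g}$ with $j$ large. Then $I$ kills $\sum_iA_iv$. If $c_j\notin g^{-1}G_0g$, the cosets $G_0gc_j^i$ are distinct, because $m$ is prime. By \eqref{free} and $I\ne0$, all the $A_iv$ would then vanish, which is impossible. So $c_j\in g^{-1}G_0g$.

Replace $v$ by a nonzero $A_iv$, whose degree lies in the same coset $G_0g$, and repeat. We find that $g^{-1}G_0g$ contains $c_j,c_{j+1},\dots$. Hence $G_0=G$.

Let $u\in\mathcal D$ be nonzero of degree $gc_jg^{-1}$. In \eqref{free} we have $A_iv=u^i\otimes v_i$ for $0\le i<m$, with some $v_i\ne0$. Applying a linear functional to the second factor gives a nonzero polynomial $p$ of degree less than $m$ with $Ip(u)=0$.

By $(*)$, the ideal $I$ of the semisimple algebra $\mathcal D$ involves only one-dimensional representations. There is at most one of these, as $G$ is perfect. So $I$ is a line stable under all homogeneous units, and its generator has $|G|$ components. This contradicts the previous step.
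\end{proof}

\section{Propagation of vanishing}\label{s:prop}

The next statement is uniform both in $\fa$ and in the congruence subgroup.

\begin{prop}\label{p:prop}
Let $k\ge1$ and let $\fp\ne\fq$ be primes of $F$. There is an integer $R_k(\fp,\fq)$ with the following property. Suppose $v_\fq(\fa)\ge R_k(\fp,\fq)$, and let $f$ be a solution on $S_\fa\cup S_{\fa\fp}$ that is invariant in weight $k$ under some congruence subgroup of $\Lambda_y$. If $f$ vanishes on $S_\fa$, then $f=0$.
\end{prop}

\begin{proof}
Suppose $f\ne0$. Below, $c$ and $C$ denote positive constants depending only on $F,m,k,\fp,\fq$.

Multiply $f$ by a fixed nonzero cusp form for $\Lambda_y$, and then replace it by the vector of its finitely many $\Lambda_y$-translates. We obtain a vector-valued solution $f$ of some fixed weight $k'$ that vanishes on $S_\fa$. The function
\[
u(x,z)=\log\Bigl(\|f(x;z)\|\prod_w(\im z_w)^{k'/2}\Bigr)
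\]
descends to $Z=\Lambda_y\backslash(S_{\fa\fp}\times\HH)$ and tends to $-\infty$ at the cusps. The space $Z$ is a connected congruence quotient of $\HH$. Normalize its measure to have mass one, and scale $f$ so that $0$ is a median of $u$.

\step{Step 1: $u$ is bounded above on most unit balls.}
Since $\log\|f\|$ is plurisubharmonic, $\Delta u\ge-C$. For $T\ge1$ the function $u_T=\min(\max(u,0),T)$ has compact support, and
\[
\int_Z|\nabla u_T|^2=-\int_Zu_T\,\Delta u\le CT.
\]
The congruence quotients of $\HH$ have a uniform spectral gap \cite{GJ}, and $u_T$ vanishes on half of $Z$. Hence $\int_Z u_T^2\le CT$, and $\{u>T\}$ has measure at most $C/T$. Thus $\int_Zu_+^{1/2}\le C$, where $u_+=\max(u,0)$.

The local boundedness estimate for subsolutions holds with any positive exponent \cite[Theorem 4.1]{HL}. It gives
\[
\sup_{B(z,1)}u_+(x,\cdot)^{1/2}\le C+C\int_{B(z,2)}u_+(x,\cdot)^{1/2}.
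\]
Integrating over $Z$, we find that
\begin{equation}\label{tight}
Z_T=\Bigl\{(x,z):\sup_{B(z,1)}u(x,\cdot)>T\Bigr\}\quad\text{has measure at most }CT^{-1/2}.
\end{equation}

\step{Step 2: most points are close to many rotations.}
Let $r=v_\fq(\fa)$. For $x\in S_{\fa\fp}$ and $0<j<r$, define a vertex $o_j(x)$ as follows. At $\fq$ it is the point of the segment $[y_\fq,x_\fq]$ at distance $2j$ from $y_\fq$. At $\fp$ it is the neighbour $x^-$ of $x_\fp$ on $[y_\fp,x_\fp]$. At all other primes it equals $y$. A \emph{$\delta$-visit} of $(x,z)$ is a pair $(j,\rho)$, where $\rho$ is a rotation fixing $o_j(x)$ and $\dist(z,z_\rho)<\delta$.

Fix a vertex $o$ that is adjacent to $y$ at $\fp$ and equal to $y$ elsewhere. Let $\rho_o$ be given by Lemma \ref{l:rot}. Let $c_1,\dots,c_s$ be given by Lemma \ref{l:alg} for the class of the image of $\rho_o$ in $\mathrm{PSL}_2(\F_\fp)$. A \emph{$\delta$-chain} of $(x,z)$ is a sequence of $\delta$-visits $(j_a,\rho_a)$, $1\le a\le s$, with $j_1<\dots<j_s$, such that:
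\begin{enumerate}
\item[(i)] under some identification of the neighbours of $x^-$ with $\mathbb P^1(\F_\fp)$, the elements $\rho_1,\dots,\rho_s$ act as $c_1,\dots,c_s$;
\item[(ii)] the two neighbours of $o_{j_a}(x)_\fq$ on $[y_\fq,x_\fq]$ lie in different $\rho_a$-orbits.
\end{enumerate}

Let $V_\delta$ be the volume of a $\delta$-ball in $\HH$. We claim that, for fixed $\delta\le1$, every point has at most $Cr$ $\delta$-visits, and that
\begin{equation}\label{count}
\#\{\delta\text{-visits}\}\le CrV_\delta,\qquad \#\{\delta\text{-chains}\}\ge c\,(rV_\delta)^s
\end{equation}
outside a subset of $Z$ whose measure tends to $0$ as $r\to\infty$, uniformly in $\fa$.

To see this, let $\alpha\in\SL_2(F_\fq)$ translate by $2$ along an axis through $y_\fq$. Choose $x_*\in S_{\fa\fp}$ with $\fq$-component $\alpha^ry_\fq$. Choose $b\in\SL_2(F_\fp)$ such that $o_j(x_*)=b\alpha^jo$. Fix $z_*\in\HH$. The probability space
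\[
\Lambda\backslash\SL_2(\A)=\Lambda_y\backslash\bigl(\SL_2(\R)^d\times K\bigr)
\]
maps onto $Z$ by $g\mapsto(g_fx_*,g_\infty z_*)$, and this map preserves measure.

Let $K_o$ be the stabilizer of $o$. For a compact open set $U\subset K_o$, let $\mathcal N_U(g)$ be the number of rotations $\rho$ with $g_f^{-1}\rho g_f\in U$ and $\dist(z_\rho,g_\infty z_*)<\delta$. A congruence subgroup has finitely many conjugacy classes of torsion elements. So $\mathcal N_U$ is bounded independently of $\delta\le1$, and unfolding shows that its mean is $c_UV_\delta$. Here $c_U>0$ if $U$ contains a $K_o$-conjugate of $\rho_o$.

The number of $\delta$-visits is $\sum_j\mathcal N_{K_o}(gb\alpha^j)$. Let $U_a$ consist of the elements of $K_o$ that act as $c_a$ at $\fp$ and satisfy (ii) for the axis of $\alpha$. It contains a conjugate of $\rho_o$, because $\mathrm{PSL}_2(\F_\fq)$ is doubly transitive on more than $m$ points. Divide $(0,r)$ into $s$ equal consecutive intervals $I_a$. The number of $\delta$-chains is at least
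\[
\prod_{a=1}^s\ \sum_{j\in I_a}\mathcal N_{U_a}(gb\alpha^j).
\]
By strong approximation and the Howe--Moore theorem, $\alpha$ acts ergodically on $\Lambda\backslash\SL_2(\A)$. The claim now follows from the mean ergodic theorem. It is uniform in $\fa$ because translation by $b$ preserves measure.

\step{Step 3: the configuration of a chain.}
Given a $\delta$-chain of $(x,z)$ and $\ii\in(\Z/m)^s$, put
\[
x_\ii=\rho_1^{i_1}\cdots\rho_s^{i_s}x,\qquad
\gamma_a=\rho_1^{i_1}\cdots\rho_{a-1}^{i_{a-1}},\qquad
\rho_a'=\gamma_a\rho_a\gamma_a^{-1}.
\]
At $\fq$, each rotation turns the final part of the segment from $y$ to $x$ about one of its vertices. By (ii) this causes no backtracking, so the distance to $y_\fq$ stays $2r$. At $\fp$, the vertex $x_\ii$ is a neighbour of $x^-$. At the other primes the rotations fix $y$. We conclude:
\begin{itemize}
\item $x_\ii\in S_\fa$ if $(x_\ii)_\fp$ is the neighbour of $x^-$ in the direction of $y_\fp$, and $x_\ii\in S_{\fa\fp}$ otherwise. By (i), the first case includes all $\ii$ with $c_1^{i_1}\cdots c_s^{i_s}=g_0$, for a suitable $g_0\in G$.
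\item When $i_a$ alone varies, $x_\ii$ runs through an orbit of the rotation $\rho_a'$. Moreover $\dist(z,z_{\rho_a'})<2s\delta$.
\item If $x_\ii\in S_{\fa\fp}$, then each $(j_a,\rho_a')$ is a $2s\delta$-visit of $(x_\ii,z)$.
\end{itemize}

Call the chain \emph{bad} if $(x_\ii,z)\in Z_T$ for some $\ii$ with $x_\ii\in S_{\fa\fp}$. For fixed $\ii$, the map
\[
\bigl(x,z,(j_a,\rho_a)_a\bigr)\longmapsto\bigl(x_\ii,z,(j_a,\rho'_a)_a\bigr)
\]
is injective, is $\Lambda_y$-equivariant, and leaves $z$ unchanged. So for fixed $\delta\le1/(2s)$ and $r\to\infty$, the mean number of bad chains is at most
\[
m^s\int_{Z_T}\#\{2s\delta\text{-visits}\}^s\le C\bigl(T^{-1/2}+o(1)\bigr)(rV_\delta)^s,
\]
by \eqref{tight} and Step 2. On the other hand, by \eqref{count}, the integral of the number of $\delta$-chains over $\{u\ge0\}$ is at least $c(rV_\delta)^s$ for large $r$.

We can therefore fix $T$, \emph{independently of $\delta$}, such that the following holds. For each small $\delta$ and all sufficiently large $r$, some point $(x,z)$ with $u(x,z)\ge0$ has a $\delta$-chain that is not bad.

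\step{Step 4: the contradiction.}
For this chain put $\Phi(\ii)=f(x_\ii;z)\prod_w(\im z_w)^{k'/2}$. Then $\|\Phi(0)\|\ge1$, and $\Phi(\ii)=0$ whenever $c_1^{i_1}\cdots c_s^{i_s}=g_0$.

By \eqref{sol}, each line sum of the functions $f(x_\ii;\cdot)$ vanishes at a point within $2s\delta$ of $z$. As the chain is not bad, Cauchy's estimates bound every line sum of $\Phi$ by $Ce^T\delta$. Lemma \ref{l:alg} gives $1\le\|\Phi(0)\|\le Ce^T\delta$. This is false if we first choose $\delta$ small and then take $r$ large.
\end{proof}

Fix primes $\fq\mid2$ and $\fq'\mid3$, and put $\fa_k=\fq'^{\,R_k(\fq,\fq')}$. Call an ideal $\fa$ \emph{$k$-reachable} if $\fa_k\mid\fa$ and $v_\fq(\fa)\ge R_k(\fp,\fq)$ for every prime $\fp\ne\fq$ dividing $\fa$.

\begin{cor}\label{c:reach}
Let $\fa$ be $k$-reachable. Let $f$ be a solution on $\bigcup_{\mathfrak b\mid\fa}S_{\mathfrak b}$ that is invariant in weight $k$ under a congruence subgroup of $\Lambda_y$. If $f$ vanishes on $S_{\fa_k}$, then it vanishes on $S_\fa$.
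\end{cor}

\begin{proof}
First raise the exponent of $\fq$, using Proposition \ref{p:prop} for the pair $(\fq,\fq')$. Then raise the other exponents, using the pairs $(\fp,\fq)$.
\end{proof}

\section{Solutions on all of $X$}\label{s:inf}

\begin{prop}\label{p:inf}
Let $k$ and $\Lambda_0$ be as in Theorem \ref{C}, and let $f$ be a $\Lambda_0$-invariant solution of weight $k$ on $X$. Then $a_t(f(x))=0$ for all $x\in X$ and all $t\in\Q\cap[0,1)$.
\end{prop}

\begin{proof}
Assume $f\ne0$, and let $\WW$ be the span of its $\Lambda$-translates. Each $h\in\WW$ is a solution fixed by a congruence subgroup. We extend $h$ linearly to $\C[X]$.

\step{Step 1: $\WW$ has finite rank.}
Suppose $h_1,\dots,h_r\in\WW$ and $x_1,\dots,x_r\in X$ satisfy
\[
\delta(z)=\det\bigl(h_j(x_i;z)\bigr)\not\equiv0.
\]
We bound $r$. An element of $\SL_2(F_\fq)\times\SL_2(F_{\fq'})$ that is large in both factors moves every $x_i$ into a set $S_\fa$ with $\fa$ $(k+4)$-reachable. By strong approximation, so does an element of $\Lambda$. Translating the $h_j$ and the $x_i$, we may assume that the $x_i$ already lie in such sets.

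Let $\Lambda'$ be a sufficiently deep principal congruence subgroup, and let $M_j(\Lambda')$ be its space of modular forms of weight $j$. For $b_1,\dots,b_r\in M_4(\Lambda')$, the sum $\sum b_jh_j$ is a solution of weight $k+4$. If it vanishes on $S_{\fa_{k+4}}$, then it vanishes at all $x_i$ by Corollary \ref{c:reach}, and so all $b_j=0$. Hence
\[
r\dim M_4(\Lambda')\le|S_{\fa_{k+4}}|\,\dim M_{k+4}(\Lambda').
\]
By the dimension formula \cite{Sh}, the ratio of these two dimensions has a finite limit, depending only on $k$ and $d$, as $\Lambda'$ shrinks. So $r$ is bounded.

From now on take $r$ maximal. By Cramer's rule there are modular forms $b_i(x)$ with
\begin{equation}\label{cramer}
\delta\cdot h(x)=\sum_{i=1}^rb_i(x)\,h(x_i)\qquad(h\in\WW,\ x\in X).
\end{equation}

\step{Step 2: the spectrum of the unipotent group.}
Choose positive reals $\lambda_w$ such that $\deg t=\sum\lambda_wt_w$ is injective on $F$. Let $\mathfrak K$ be the field of formal series $\sum_{t\in F}a_tq^t$ with finitely many terms below any given degree. The \emph{order} of a series is the least degree occurring in it.

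Let $\psi$ be the character of $\A_f$ that extends $\exp(2\pi i\,\mathrm{tr}_{F/\Q})$. Every vector of $\WW$ or of $\C[X]$ is fixed by a lattice in $\nn(F)$. Finite Fourier analysis therefore defines, for each compact open $U\subset\A_f$, a projection $e_U$ on each of these spaces. It projects onto the part where $b\mapsto\nn(-b)$ has spectrum in $\{b\mapsto\psi(ub):u\in U\}$.

Since $h(\xi;z+b)=(\nn(-b)h)(\nn(-b)\xi;z)$ for $\xi\in\C[X]$, we have:
\begin{equation}\label{freq}
\text{the exponents of }(e_Uh)(e_{U'}\xi)\text{ lie in }U+U'.
\end{equation}
For fixed $(h,x,t)$, the function $U\mapsto a_t((e_Uh)(x))$ is a compactly supported distribution on $\A_f$. Call $(t,u)$ \emph{active} if $u$ lies in its support for some $h$ and $x$.

We claim that there are no active pairs $(t_0,u_0),\dots,(t_r,u_r)$ such that, for all $i\ne j$, the element $t_i-u_i+u_j$ lies outside the set
\[
\Theta=\Bigl\{t\in F:\ t\text{ totally nonnegative},\ \deg t\le\sum_i\deg t_i\Bigr\}.
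\]
Suppose such pairs exist, with corresponding $h'_i$ and $x'_i$. The set $\Theta$ meets each compact subset of $\A_f$ in a finite set. So we can choose compact open sets $U_i$ near $u_i$ such that $a_{t_i}((e_{U_i}h'_i)(x'_i))\ne0$ and $t_i-U_i+U_j$ misses $\Theta$ for $i\ne j$.

Consider the matrix with entries $(e_{U_j}h'_j)(e_{t_i-U_i}x'_i)$. All entries have nonnegative order. By \eqref{freq}, the $i$th diagonal entry has order at most $\deg t_i$, and the off-diagonal entries have order greater than $\sum\deg t_i$. So the determinant is nonzero, contrary to the maximality of $r$. This proves the claim.

The claim has two consequences. First, each of our distributions has finite support. Indeed, from an infinite compact support we could choose $u_0,\dots,u_r$ successively, since each choice excludes only finitely many others.

Second, the elements $u$ occurring in active pairs lie in at most $r$ classes modulo $F$. The action of the diagonal subgroup of $\Lambda$ shows that this set of classes is stable under multiplication by $4$. So $(4^i-4^j)u\in F$ for some $i\ne j$, and therefore $u\in F$.

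\step{Step 3: a formal frame fixed by $\nn(F)$.}
For $h\in\WW$ and $u\in F$, let $h_u(x)\in\mathfrak K$ be the limit of $(e_Uh)(x)$ as $U$ shrinks to $u$. By Step 2 this limit exists, and $h(x)=\sum_uh_u(x)$ in $\mathfrak K$.

Let $\VV$ be the complex span of all the functions $q^{-u}h_u\colon X\to\mathfrak K$. They satisfy \eqref{cramer}. The upper triangular subgroup of $\Lambda$ acts on these formal series by the same formulas as on functions. The space $\VV$ is fixed pointwise by $\nn(F)$ and is stable under the diagonal subgroup.

The fixed field of $\nn(F)$ in $\mathfrak K$ is $\C$. Considering a shortest linear relation, we see that elements of $\VV$ that are independent over $\C$ are independent over $\mathfrak K$. So $\dim\VV\le r$ by \eqref{cramer}. A $\mathfrak K$-linear relation among the values at $x_1,\dots,x_r$ that holds on $\VV$ also holds on $\WW$, and so is trivial. Hence $\dim\VV=r$. For a basis $g_1,\dots,g_r$, the matrix $P=(g_j(x_i))$ is invertible over $\mathfrak K$.

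Fix a real place $w$. For $0\ne g\in\VV$, let $\iota_w(g)\in\R$ be the infimum of $t_w$ over the exponents $t$ of all the $g(x)$. The conditions $\iota_w\ge c$ define nested subspaces of $\VV$, so $\iota_w$ takes finitely many values. The set of values is stable under multiplication by $4$. Hence $\iota_w=0$. It follows that
\begin{equation}\label{pos}
a_t(h_u(x))\ne0\quad\Longrightarrow\quad 0\le u_w\le t_w\ \text{ for all }w.
\end{equation}

\step{Step 4: the frame converges.}
We use the classical majorant argument for Mahler equations. Let $a=\diag(2,\frac12)$. Then $g(x;z)$ is a fixed multiple of $(ag)(ax;4z)$. Applying \eqref{cramer} at the points $ax_i$ gives
\[
P(z)=B(z)\,P(4z)\,A,
\]
where $A$ is constant and the entries of $B$ are quotients of modular forms.

Put $\|\sum a_tq^t\|_R=\sum|a_t|e^{-R\deg t}$. For large $R$ the denominator of $B$ is dominated by its leading term, so $\|B\|_R<\infty$. Fix such an $R$, and let $P_T$ be the truncation of $P$ at degree $T$. For all large $T$ and any $T_0>0$,
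\[
\|P_T\|_R\le C\|P_T\|_{4R}\le C\|P_{T_0}\|_{4R}+Ce^{-3RT_0}\|P_T\|_R,
\]
with $C$ independent of $T$ and $T_0$. Taking $T_0$ large gives $\|P\|_R<\infty$. The exponents of $P$ are totally nonnegative, so $P$ converges on the tube $\{2\pi\im z_w>R\lambda_w\text{ for all }w\}$.

By \eqref{cramer}, every $g(x)$ with $g\in\VV$ defines a meromorphic function on this tube, with poles in $\{\delta=0\}$. The formal transformation rules hold for these functions, as one sees by clearing denominators. Invariance under $\nn(F)$ then puts the poles in every $F$-translate of $\{\delta=0\}$. A nonzero holomorphic function cannot vanish on a translate of $\R^d$, so there are no poles. The action of $a$ now extends all the $g(x)$ holomorphically to $\HH$.

Let $\WW_z,\VV_z\subset\C^X$ be the spaces of values of $\WW$ and $\VV$ at $z$. Both have dimension $r$ for every $z$. Indeed, the locus where the dimension drops lies in a proper analytic set and is invariant under translation by $F$, so it is empty. By \eqref{cramer}, $\WW_z=\VV_z$ where $\delta(z)\ne0$, and hence everywhere by continuity.

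Thus $g_1,\dots,g_r$ is an $\nn(F)$-invariant holomorphic frame of the $\Lambda$-equivariant bundle $(\WW_z)$. Every section of this bundle satisfies \eqref{sol}.

\step{Step 5: the contradiction.}
Suppose $a_t(f(x))\ne0$ with $t\in\Q\cap[0,1)$. Then $a_t(f_u(x))\ne0$ for some $u$. We have $u\in\OO_F$, because $f$ is fixed by $\nn(\fd^{-1})$. By \eqref{pos}, $u=0$.

So $f_0$ is a nonzero element of $\VV$ fixed by the diagonal matrices in $\Lambda_0$. Hence $\VV$ contains a nonzero $s$ with $\diag(\lambda,\lambda^{-1})s=\mu(\lambda)s$ for all $\lambda\in F^\times$, where the character $\mu$ is trivial on a finite index subgroup of $\OO_F^\times$.

For a nonzero column vector $v\in F^2$, put $s_v=\gamma s$, where $\gamma\in\Lambda$ has first column $v$. This is well defined because $\nn(F)$ fixes $s$. We have $\gamma s_v=s_{\gamma v}$ and $s_{\lambda v}=\mu(\lambda)s_v$. Write $s_{(0,1)}=\sum\phi_j(z)g_j$ with $\phi_j$ holomorphic. Then
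\begin{equation}\label{chart}
s_{(b,1)}=\sum_j\phi_j(z-b)\,g_j\qquad(b\in F),
\end{equation}
and the right side is smooth in $b\in\R^d$. Likewise $b\mapsto s_{\gamma(b,1)}$ extends smoothly to $\R^d$ for each $\gamma\in\Lambda$.

Evaluate $s_{(b,1)}=\mu(b)s_{(1,1/b)}$ at a point $(x,z)$ where $s\ne0$, with all $|b_w|$ large. This shows that $\mu$ agrees with a smooth function on an open set, so it extends to a continuous character of $(\R^\times)^d$. Therefore each function $v\mapsto s_v(x;z)$ extends smoothly to $(\R^2\setminus0)^d$.

Let $I_z$ be the span of these functions as $x$ varies. By \eqref{chart}, $I_z$ has constant finite positive dimension and depends holomorphically on $z$. We have $\gamma I_z=I_{\gamma z}$ for $\gamma\in\Lambda$, and so by density for $\gamma\in\SL_2(\R)^d$. Differentiating this identity and using holomorphy in $z$, we see that $I_z$ is stable under the Borel subalgebra of $\mathfrak{sl}_2(\C)^d$ that fixes $z$.

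By Lie's theorem, some nonzero $p\in I_z$ is killed by the nilradical. In the factor $w$, the nilradical acts through the vector field $(v_1-z_wv_2)(z_w\partial_1+\partial_2)$. So $p$ is a holomorphic function of the variables $v_{1,w}-z_wv_{2,w}\in\C^\times$. It is homogeneous under $(\R^\times)^d$ with character $\mu$, so up to a scalar
\[
p(v)=\prod_w(v_{1,w}-z_wv_{2,w})^{\kappa_w},\qquad \kappa_w\in\Z.
\]
Since $\mu$ is trivial on a finite index group of units, Dirichlet's unit theorem shows that all $\kappa_w$ are equal.

Now take $z=z_\rho$ for a rotation $\rho$. Since $J(\rho,z_\rho)=1$, we have $p(\rho v)=p(v)$. For the same reason, $s_{\rho^{-i}v}(x;z_\rho)=s_v(\rho^ix;z_\rho)$. So \eqref{sol} shows that every function in $I_{z_\rho}$ has sum zero over each $\rho$-orbit. Hence $mp=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $\mathcal K_N$ be the space of $\Lambda_0$-invariant solutions of weight $k$ on $X_N$. These spaces are finite dimensional and form an inverse system under divisibility. The inverse limit $\mathcal K_\infty$ is the space of such solutions on $X$.

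For $\fa_k\mid N$, the images of the $\mathcal K_N$ under restriction to $S_{\fa_k}$ decrease with $N$. So they are constant for all multiples of some $N_1$. We may take $N_1$ divisible by $\fa_k$ and by the given integer. As the $\mathcal K_N$ are finite dimensional, this stable image is the image of $\mathcal K_\infty$.

For large $j$, the ideal generated by $N=2^jN_1$ is $k$-reachable. Given $f\in\mathcal K_N$, choose $f'\in\mathcal K_\infty$ that agrees with $f$ on $S_{\fa_k}$. By Corollary \ref{c:reach}, $f=f'$ on $S_N$. Now apply Proposition \ref{p:inf} to $f'$.
\end{proof}

This completes the proofs of Theorems \ref{A} and \ref{B}.

\end{document}
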